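\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Scheduling with Precedences using\\ a Constant Number of Sherali-Adams Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the time-indexed LP for minimizing the makespan of $n$ unit jobs with precedence constraints on $m$ identical machines. Garg proved that, for fixed $m$ and $\epsilon$, polylogarithmically many rounds of the Sherali-Adams hierarchy bring its integrality gap down to $1+\epsilon$. Recent combinatorial algorithms solve the problem exactly for fixed $m$, but they give no bound on this relaxation.

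We show that $(2/\epsilon)^{O(m^2/\epsilon^3)}$ rounds are enough, independently of $n$. This answers a question of Mathieu from 2010. We also show that, under the Small Set Expansion Hypothesis, the problem is NP-hard to approximate within $1.03$ on two machines once jobs may have length $1$ or $2$.
\end{abstract}

\section{Introduction}
We are given $n$ jobs of unit length, a partial order $\prec$ on them, and $m$ identical machines. A schedule places each job in one of the time slots $1,2,\dots$, with at most $m$ jobs per slot, so that $j$ comes in an earlier slot than $i$ whenever $j\prec i$. We want to minimize the makespan, the last slot used.

When $m$ is part of the input, Graham's list scheduling \cite{G66} has ratio $2-1/m$. A ratio below $4/3$ is NP-hard \cite{LRK78}, and Svensson \cite{Sve10} ruled out every constant below $2$ under a variant of the Unique Games Conjecture.

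For constant $m$ much more is possible. Levey and Rothvoss \cite{LR16} gave a $(1+\epsilon)$-approximation in slightly more than quasi-polynomial time, and Garg \cite{Gar18} made it quasi-polynomial. Li \cite{Li21} reduced the time to $n^{O_{m,\epsilon}((\log\log n)^3)}$, and Das and Wiese \cite{DW22} found a simpler quasi-polynomial scheme. After a subexponential exact algorithm \cite{NSW25}, a 2026 manuscript of OpenAI \cite{OAI26} solved the case $m=3$ in polynomial time. Jansen \cite{Jan26} extended this to every fixed $m$, with running time $m^{O(m^2)}n^{O(m^2)}$.

The question that prompted the work on approximation schemes concerns linear programming, and it has outlasted these algorithms. The time-indexed LP \eqref{lp} has integrality gap at least $2-\frac{2}{m+1}$ (see \cite{LR16}). Mathieu \cite{Dag10} asked whether $f(m,\epsilon)$ rounds of the Sherali-Adams hierarchy \cite{SA90} reduce the gap to $1+\epsilon$, for some function $f$ that does not depend on $n$. The question is repeated in \cite{Ban17,Gar18}. Levey and Rothvoss needed $(\log n)^{O_{m,\epsilon}(\log\log n)}$ rounds. Garg needed $O_{m,\epsilon}(\log^{O(m^2/\epsilon^2)}n)$ rounds, and to our knowledge this has remained the best bound. The later algorithms start from an actual optimal schedule, which they guess in part or rearrange by exchanges. A feasible point of the hierarchy does not come with such a schedule, so their analyses do not bound the gap.

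\subsection{Our Result}
We answer Mathieu's question in the affirmative.

\begin{theorem}\label{thm:main}
For all $m\ge1$ and $\epsilon\in(0,1]$ there is an $r=(2/\epsilon)^{O(m^2/\epsilon^3)}$ such that LP \eqref{lp} with $r$ rounds of Sherali-Adams has integrality gap at most $1+\epsilon$. If the lifted LP is feasible for $T$, a schedule of makespan at most $(1+\epsilon)T$ can be found deterministically in time $n^{O(r)}$.
\end{theorem}

The LP for a horizon $T\le n$ has a variable $y_{jt}$ for each job $j\in[n]$ and slot $t\in[T]$:
\begin{equation}\label{lp}
\begin{aligned}
\textstyle\sum_{t}y_{jt}&=1 &&\text{for all } j,\\
\textstyle\sum_{j}y_{jt}&\le m &&\text{for all } t,\\
\textstyle\sum_{t'\le t}y_{jt'}&\ge\textstyle\sum_{t'\le t+1}y_{it'} &&\text{for all } j\prec i \text{ and } 0\le t<T,\\
y_{jt}&\ge0 &&\text{for all } j,t.
\end{aligned}
\end{equation}

What is new in Theorem~\ref{thm:main} is the number of rounds. The approximation scheme it yields runs in polynomial time, but it is not faster than the exact algorithm of \cite{Jan26}.

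Garg also asked for a $(1+\epsilon)$-approximation with constant $m$ and jobs of arbitrary length. Kulkarni, Li, Tarnawski and Ye \cite{KLTY20} gave one, in superpolynomial time, when jobs may be preempted. They also gave evidence that $o(\log n)$ rounds do not suffice without preemption. We show that, under a standard hypothesis, Theorem~\ref{thm:main} has no algorithmic counterpart there. The short proof is in the Appendix.

\begin{theorem}\label{thm:hard}
Assume the Small Set Expansion Hypothesis \cite{RS10}. It is NP-hard to approximate within a factor $1.03$ the makespan of non-preemptive jobs of lengths $1$ and $2$ with precedence constraints on two identical machines.
\end{theorem}

\subsection{Overview of Our Algorithm}

\paragraph{Previous approach.}
The algorithms of \cite{LR16,Gar18} divide the horizon recursively. In each interval they condition until the jobs that are spread widely over it form only short chains. They then solve the subintervals independently, trim the windows of the wide jobs, and insert those jobs in order of deadline. A few jobs are discarded and put back at the end. The number of rounds grows with $n$ for two reasons. A recursive call inherits the conditionings of all its ancestors. Also, the losses of the levels add up, so each level must be accurate to about $\epsilon/\log n$.

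\paragraph{Our approach.}
We keep the discarding, the trimming and the independent recursive calls. As in \cite{Li21,DW22}, the window of a job is derived from the positions of selected predecessors and successors. Three changes remove the dependence on $n$.

First, we do not insert jobs level by level. The recursion only assigns an interval to each job, and a single pass of list scheduling then places all jobs. We prove that this pass succeeds if every time interval $U$ contains little more than $m|U|$ of the assigned intervals, and if the movable jobs inside $U$ have no chain longer than $2\delta|U|$. Here $\delta$ depends only on $\epsilon$, however many scales are present.

Second, a recursive call forgets all conditionings outside its own interval. Dropping conditionings is the usual way to round the hierarchy on a tree decomposition (see \cite{BO04}). The difficulty here is that the call must still know that its jobs lie in its interval. We ensure this by following each long chain, once found, through all later levels. The first and last job of the chain in a cell hold the other jobs of that cell in place, so two conditionings per chain and cell are enough. A long chain uses a $\delta$ fraction of a machine, so an average slot sees only $m/\delta$ chains.

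Third, we must discard the jobs whose short windows cross a boundary between two calls. We choose the boundaries by averaging over several scales, in the spirit of Baker's shifting technique \cite{Bak94} and the good batches of \cite{Gar18}. We cut only at \emph{odd} multiples of the chosen scale. As a result, a job with an unchanging window is at risk at only a constant number of scales. The changes of windows are charged to the long chains that cause them.

\section{Preliminaries on Sherali-Adams Hierarchy}
Write the constraints of \eqref{lp} as $\sum_e a_ey_e\ge b$, where $e$ ranges over pairs $(j,t)$. The $r$-round lift has a variable $y_S$ for every set $S$ of at most $r+1$ pairs, with $y_\emptyset=1$. Among its constraints are
\begin{equation}\label{sa}
\textstyle\sum_e a_e\,y_{S\cup\{e\}}\ge b\,y_S\qquad\text{for every constraint of \eqref{lp} and every } |S|\le r,
\end{equation}
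and we use no others. The lift can be solved in time $n^{O(r)}$. We fix a feasible solution of it. Note that $n\le mT$, and that the first and last constraints of \eqref{lp} lift to give $0\le y_{S\cup\{e\}}\le y_S$.

\paragraph{Conditioning.}
A set $\alpha$ of at most $r$ pairs is \emph{admissible} if $y_\alpha>0$. By \eqref{sa}, the vector $y^\alpha_e=y_{\alpha\cup\{e\}}/y_\alpha$ is then feasible for \eqref{lp}, and it equals $1$ on $\alpha$. If $(p,t)\in\alpha$, we say that $p$ is \emph{pinned} at $t$. Subsets of admissible sets are admissible. If $|\alpha|<r$ and $y^\alpha_e>0$, then $\alpha\cup\{e\}$ is admissible. A coordinate of $y^\alpha$ that is zero stays zero when $\alpha$ grows.

\paragraph{Windows.}
The length $|U|$ of an interval $U$ is its number of slots. The \emph{window} of a job $j$ under $\alpha$ is $W_j=[\lo(j),\hi(j)]$, where
\[
\lo(j)=\max\big(\{1\}\cup\{t:(p,t)\in\alpha,\ p\preceq j\}\big),\qquad
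\hi(j)=\min\big(\{T\}\cup\{t:(p,t)\in\alpha,\ j\preceq p\}\big).
\]

\begin{observation}\label{obs:win}
Let $\alpha$ be admissible.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $y^\alpha_{jt}>0$ then $t\in W_j$. Hence, for any set $S$ of slots, at most $m|S|$ jobs have their window inside $S$. Two jobs $j\prec i$ cannot have the same window of length one.
\item If $j\preceq i$, then $\lo(j)\le\lo(i)$ and $\hi(j)\le\hi(i)$.
\item Pinning a job $p$ can only shrink windows. If an endpoint of a window changes, then its old and new values both lie in the old window of $p$.
\item If $W_j\subseteq P$, then deleting from $\alpha$ all pairs with slots outside $P$ does not change $W_j$.
\end{enumerate}
\end{observation}
\begin{proof}
Part (i) follows from the feasibility of $y^\alpha$, and (ii) from the transitivity of $\prec$. For (iii), let $p$ be pinned at $t\in W_p$. If $\hi(j)$ changes, then $j\preceq p$, the new value is $t$, and the old values satisfy $t<\hi(j)\le\hi(p)$. The other endpoint is symmetric. For (iv), the pairs that attain $\lo(j)$ and $\hi(j)$, if any, have their slots in $P$.
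\end{proof}

All our conditioning is done by the following lemma.

\begin{lemma}\label{lem:split}
Let $U$ be an interval partitioned into $k$ intervals, called cells. Let $\alpha$ be admissible with $|\alpha|+2k\le r$, and let $C$ be a chain of jobs with windows inside $U$. We can divide $C$ into at most $k$ consecutive blocks and pin the first and last job of each block, keeping $\alpha$ admissible. The two ends of a block are pinned in the same cell, and different blocks use different cells.
\end{lemma}
\begin{proof}
Pin the first job $p$ of $C$ at a slot $t$ with $y^\alpha_{pt}>0$, and let $I$ be the cell of $t$. Under the new $\alpha$, let $p'$ be the last job of $C$ that has positive mass on some slot $t'\le\max I$, and pin $p'$ at $t'$. Since $p\preceq p'$, we have $t'\ge t$, so $t'\in I$. The jobs from $p$ to $p'$ form the first block. The remaining jobs of $C$ have all their mass in cells after $I$, and we repeat with them.
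\end{proof}

\section{Algorithm}
Logarithms are to base $2$. Set
\begin{gather*}
q=\lceil 3/\epsilon\rceil,\qquad \lambda=16q,\qquad \delta=\frac1{64q^2},\qquad K=\frac{m^2q}{\delta},\\
g=\lceil\log q\rceil+8,\qquad L=16gK,\qquad F=2^L,\qquad r=6KF^2 .
\end{gather*}
Then $r=2^{O(m^2q^3\log q)}$, as claimed in Theorem~\ref{thm:main}. We will prove the following.

\begin{theorem}\label{thm:partial}
From a solution of the $r$-round lift we can compute a feasible schedule of all but at most $2T/q$ jobs, with makespan at most $T+T/q$.
\end{theorem}

To deduce Theorem~\ref{thm:main}, put the missing jobs back one at a time. Give each a new slot directly after its last scheduled predecessor, or at the start if it has none. By transitivity, its scheduled successors come later. The final makespan is at most $T+3T/q\le(1+\epsilon)T$.

\paragraph{Cells.}
Let $H\ge1$ be the least integer with $F^H\ge T$, and put $s_h=F^{H-h}$ for $0\le h\le H$. The \emph{cells of phase $h$} are the intervals $[(i-1)s_h+1,\,is_h]$ for integers $i\ge 1$. Some of them extend past $T$, which does no harm. We identify an integer $x$ with the boundary between slots $x$ and $x+1$. Thus $[a,b]$ \emph{crosses} $x$ if $a\le x<b$.

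\paragraph{Strands.}
Each job starts out \emph{free} and may become \emph{tracked}, after which it stays tracked. Tracked jobs are grouped into strands. A \emph{strand} is a chain whose first and last jobs are pinned in a common cell, so every job of a strand has its window inside that cell. The blocks produced by Lemma~\ref{lem:split} are strands.

\paragraph{Algorithm.}
The recursive procedure below either discards a job or gives it an interval $[r_j,d_j]\subseteq[1,T]$. A call has a phase $h$, an interval $R$ called its \emph{region}, a set $J$ of jobs, and its own admissible set $\alpha$. We start with $\mathrm{Assign}(1,[1,s_0],[n],\emptyset)$.

\medskip\noindent\textbf{Assign$(h,R,J,\alpha)$:}
\begin{enumerate}[label=\textbf{Step \arabic*:},leftmargin=*]
\item \textbf{Refining the strands.} Each strand in $J$ lies in a cell of phase $h-1$, which consists of $F$ cells of phase $h$. Apply Lemma~\ref{lem:split} to each strand, and replace it by the resulting blocks.

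\item \textbf{Tracking long chains.} Look for an interval $U\subseteq R$ that is a union of cells of phase $h$, and a chain $C$ of more than $\delta|U|$ free jobs of $J$ with windows inside $U$. Apply Lemma~\ref{lem:split} to $C$, make its jobs tracked, and add its blocks to the strands. Record $U$ as a \emph{range} of phase $h$ (ranges are counted with multiplicity). Repeat until no such $U$ and $C$ exist.

\item \textbf{Cutting.} If $h<H$, choose a \emph{spacing} $\Lambda\in\{2s_h,4s_h,\dots,2^Ls_h\}$ and cut $R$ at the odd multiples of $\Lambda/2$. If $h=H$, let $\Lambda=1$ and cut $R$ into single slots. The resulting \emph{pieces} have length at most $\Lambda$. A job of $J$ whose window crosses a cut is \emph{settled} as follows.
\begin{itemize}
\item If $|W_j|<(\lambda+2)\Lambda$, discard $j$.
\item Otherwise $j$ is called \emph{flexible}, and $[r_j,d_j]$ is the union of the pieces strictly between those containing $\lo(j)$ and $\hi(j)$. This interval has length at least $\lambda\Lambda$.
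\end{itemize}
For $h<H$ we use the spacing that discards the fewest jobs.

\item \textbf{Recursion.} For a piece $P$, let $J_P$ be the jobs of $J$ with window inside $P$.
\begin{itemize}
\item If $h=H$, the jobs of $J_P$ are called \emph{fixed}, and their interval is the single slot $P$.
\item If $h<H$ and $\sum_U|U\cap P|>K|P|$, the sum being over all ranges recorded so far, then $P$ is \emph{overloaded} and we discard $J_P$.
\item Otherwise call $\mathrm{Assign}(h+1,P,J_P,\alpha_P)$, where $\alpha_P$ consists of the pairs of $\alpha$ whose slots lie in $P$.
\end{itemize}
\end{enumerate}

When the recursion has finished, add an \emph{extra slot} $t+\frac12$ after every slot $t<T$ that is divisible by $q$. Place each fixed job in its slot. Then go through all slots in order and fill the remaining positions with available flexible jobs, smallest $d_j$ first. A flexible job $j$ is \emph{available} in slot $t$ if it is not yet scheduled, $r_j\le t$, and all its flexible predecessors are in earlier slots.

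Regions of the same phase are disjoint, so there are at most $FT$ calls per phase. Step 2 needs only longest-chain computations. The running time is therefore $n^{O(r)}$, including the time to solve the lift.

\section{Analysis}
We first show that $r$ rounds suffice, then that at most $2T/q$ jobs are discarded, and finally that all other jobs are scheduled. Together these prove Theorem~\ref{thm:partial}. We begin with the invariants of the recursion.

\begin{observation}\label{obs:inv}
At the start of a call of phase $h$, the region $R$ is a union of at most $F$ cells of phase $h-1$, the set $\alpha$ is admissible, and all jobs of $J$ have their windows inside $R$. There are at most $KF$ strands in $J$, and $\alpha$ pins exactly their first and last jobs. Tracked jobs are never settled, and no job is discarded in phase $H$.
\end{observation}
\begin{proof}
The statements about the start of a call hold for the first call. Suppose they hold for a call of phase $h$. Then Steps 1 and 2 can be carried out, by Lemma~\ref{lem:rounds} below. The ends of an old strand are ends of new strands, so $\alpha$ still pins exactly the ends of the strands. Cuts fall on cell boundaries. Hence a tracked job is not settled, and each strand goes entirely to one piece, together with its pins.

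Let $h<H$ and let $P$ be a piece. It is a union of at most $\Lambda/s_h\le F$ cells. The set $\alpha_P$ is admissible, and it gives the jobs of $J_P$ the same windows as $\alpha$, by Observation~\ref{obs:win}(iv). Step 1 replaces a strand by at most one strand in each smaller cell, and Step 2 creates at most one strand in each cell of the range. By induction, the number of strands in a cell is at most the number of ranges containing it. If $P$ is not overloaded, it therefore contains at most $K|P|/s_h\le KF$ strands.

Let $h=H$. Cells are now single slots. After Step 2 every free job has $|W_j|\ge1/\delta\ge\lambda+2$, since otherwise $U=W_j$ and $C=\{j\}$ would be a valid choice. So free jobs become flexible and tracked jobs become fixed.
\end{proof}

\subsection{Bounding number of rounds of Sherali-Adams}

\begin{lemma}\label{lem:rounds}
In a call that starts as in Observation~\ref{obs:inv}, every application of Lemma~\ref{lem:split} satisfies $|\alpha|+2k\le r$.
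\end{lemma}
\begin{proof}
Initially $|\alpha|\le2KF$. Step 1 makes at most $KF$ applications with $k=F$. In Step 2, an application with range $U$ has $k=|U|/s_h$ and uses a chain of more than $\delta|U|$ jobs. These chains are disjoint subsets of $J$, and $|J|\le m|R|\le mF^2s_h$ by Observation~\ref{obs:win}(i). So the values of $k$ in Step 2 sum to at most $mF^2/\delta\le KF^2$. The total is at most $2KF+2KF^2+2KF^2\le r$.
\end{proof}

\subsection{Bounding number of jobs discarded}
Let $Z_h$ be the total length of the ranges of phase $h$, and let $Z=\sum_hZ_h$. Each range $U$ accounts for more than $\delta|U|$ newly tracked jobs, so
\begin{equation}\label{eq:Z}
Z\le n/\delta\le mT/\delta .
\end{equation}

\subsubsection{Jobs discarded in overloaded pieces}

\begin{lemma}\label{lem:over}
At most $T/q$ jobs are discarded in Step 4 over all calls.
\end{lemma}
\begin{proof}
We never recurse on an overloaded piece, so the overloaded pieces are pairwise disjoint. Their total length is thus at most $Z/K$. By Observation~\ref{obs:win}(i) and \eqref{eq:Z}, they hold at most $mZ/K\le T/q$ jobs.
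\end{proof}

\subsubsection{Jobs discarded at cuts}
A job $j$ is \emph{present} in phase $h$ if it belongs to the job set of a call of that phase. We then write $W_j^h$ for its window at the end of Step 2 of that call. It is \emph{moved} in phase $h$ if its window changes during Step 2. It is \emph{exposed} in phase $h<H$ if $W^h_j$ crosses a multiple of $s_h$ that is not a multiple of $s_{h-1}$. Observation~\ref{obs:win}(iii) gives two facts.
\begin{enumerate}[label=(M\arabic*),itemsep=0pt]
\item Step 1 of phase $h$ keeps each endpoint of a window in its cell of phase $h-1$.
\item When an endpoint changes in Step 2, its old and new values lie in a common range of that phase.
\end{enumerate}

\begin{lemma}\label{lem:spacing}
In a call of phase $h<H$, the number of jobs discarded in Step 3 is at most $g/L$ times the number of exposed jobs of the call.
\end{lemma}
\begin{proof}
For each of the $L$ spacings, the cuts are multiples of $s_h$ and not of $s_{h-1}=2^Ls_h$. So only exposed jobs can be discarded. It suffices to show that a job $j$ is discarded by at most $g$ spacings.

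Suppose that $\Lambda<\Lambda'$ both discard $j$. Then $W_j^h$ crosses an odd multiple of $\Lambda/2$ and an odd multiple of $\Lambda'/2$. These are distinct multiples of $\Lambda/2$, so $\Lambda/2<|W^h_j|<(\lambda+2)\Lambda$. At most $\lceil\log(2\lambda+4)\rceil\le g-1$ spacings satisfy these inequalities. Every spacing that discards $j$, except the largest, is one of them.
\end{proof}

To count exposures, we first count moves.

\begin{lemma}\label{lem:moved}
At most $3m(Z_h+Z_{h+1})$ jobs are moved in phase $h$ and still present in phase $h+2$.
\end{lemma}
\begin{proof}
Decompose the union of the ranges of phases $h$ and $h+1$ into maximal intervals. Extend each such interval $Y$ by $|Y|$ slots on both sides, and let $S$ be the union of the extended intervals. Then $|S|\le3(Z_h+Z_{h+1})$.

Let $j$ be a job as in the statement. By (M2), an endpoint of $W_j^h$ lies in a range $U$ of phase $h$. Let $Y\supseteq U$ be the maximal interval containing it, so $|Y|\ge s_h$. The endpoint stays in $U$ during Step 1 of phase $h+1$ by (M1), and it stays in $Y$ during Step 2 by (M2). Since $j$ is present in phase $h+2$, the window $W_j^{h+1}$ lies in a piece of phase $h+1$ and has length at most $s_h$. Hence $W_j^{h+1}\subseteq S$.

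By Observation~\ref{obs:win}(i), a region $R$ of phase $h+1$ has at most $m|S\cap R|$ such jobs. These regions are disjoint, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:exposed}
There are at most $16KT/q$ pairs $(j,h)$ such that $j$ is exposed in phase $h$.
\end{lemma}
\begin{proof}
Fix $j$. Let $e$ be the last phase in which it is present, and let $\mu_j$ be the number of phases $h\le e-2$ in which it is moved. Let $h_1<\dots<h_k$ be the phases up to $e-3$ in which it is exposed.

We claim that for $i<k$, the job $j$ is moved in some phase of $[h_i+1,\,h_{i+1}+1]$. Write $h=h_i$ and $h'=h_{i+1}$. The window $W_j^h$ crosses a multiple $x$ of $s_h$. The window $W_j^{h'}$ crosses a multiple $x'$ of $s_{h'}$ that is not a multiple of $s_{h'-1}$. So $x$ and $x'$ are distinct multiples of $s_{h'}$. If the claim fails, then by (M1) the window $W_j^{h'+1}$ still crosses both, and its length exceeds $s_{h'}$. No piece of phase $h'+1$ is that long, so $j$ is settled in phase $h'+1<e$. This is a contradiction.

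The intervals $[h_i+1,\,h_{i+1}+1]$ end no later than $e-2$, and each phase lies in at most two of them. Thus $k\le2\mu_j+1$, and $j$ is exposed at most $2\mu_j+4$ times in all. Lemma~\ref{lem:moved} gives $\sum_j\mu_j\le6mZ$. By \eqref{eq:Z}, the number of pairs is at most $4n+12mZ\le16m^2T/\delta=16KT/q$.
\end{proof}

By Lemmas~\ref{lem:spacing} and~\ref{lem:exposed}, Step 3 discards at most $(g/L)\cdot16KT/q=T/q$ jobs over all calls. With Lemma~\ref{lem:over}, at most $2T/q$ jobs are discarded.

\subsection{Scheduling the remaining jobs}
From now on we consider only fixed and flexible jobs. The interval of a job lies inside each of its windows, and the interval of a flexible job has length at least $\lambda$.

\begin{lemma}\label{lem:intervals}
The intervals $[r_j,d_j]$ have the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $j\prec i$, then $r_j\le r_i$ and $d_j\le d_i$. If one of the two jobs is fixed, then $d_j<r_i$.
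\item Each slot has at most $m$ fixed jobs.
\item For every interval $U$ with $|U|\ge\lambda$, at most $(1+2/\lambda)m|U|$ jobs have their interval inside $U$. Every chain of flexible jobs among them has at most $2\delta|U|$ jobs.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider Step 3 of the last call whose job set contains both jobs. We use Observation~\ref{obs:win}(ii) in each case. If both jobs are settled there, both are flexible, and trimming to whole pieces preserves the order of their endpoints.

Suppose that only $j$ is settled. Then $W_i$ lies in a piece $P$, and $\hi(j)$ lies in $P$ or an earlier piece. So $[r_j,d_j]$ ends before $P$, and $d_j<r_i$. The case where only $i$ is settled is symmetric.

Suppose that neither is settled. Then the piece of $j$ is not after the piece of $i$. The two pieces differ, by the choice of the call if $h<H$, and by Observation~\ref{obs:win}(i) if $h=H$. Again $d_j<r_i$.

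(b) A slot lies in at most one region of phase $H$. Apply Observation~\ref{obs:win}(i) in that region.

(c) Let $U=[a,b]$. Call a call \emph{fine} if its spacing is at most $|U|/\lambda$. All calls of phase $H$ are fine. Let $\mathcal F$ be the set of fine calls that have no fine proper ancestor. Their regions are disjoint. For a call in $\mathcal F$ with region $R$, let $U_R$ be the union of its pieces that meet $[a-1,b+1]$. This is an interval made of cells of the call's phase, or it is empty. It reaches at most $|U|/\lambda$ slots beyond each end of $U$. Therefore
\[
\textstyle\sum_{\mathcal F}|U_R|\le(1+2/\lambda)|U| .
\]

Let $[r_j,d_j]\subseteq U$. The call that assigned this interval is fine, because either it has phase $H$ or its spacing satisfies $\lambda\Lambda\le|U|$. So $j$ belongs to the job set of a call in $\mathcal F$, say with region $R$. At the end of Step 2 of that call we have $W_j\subseteq U_R$. Indeed, if $j$ is settled there, then $W_j$ is covered by $[r_j,d_j]$ and the two pieces next to it. Otherwise $W_j$ lies in a single piece, which contains $[r_j,d_j]$.

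By Observation~\ref{obs:win}(i), this call contributes at most $m|U_R|$ jobs. Flexible jobs are never tracked, so by the stopping rule of Step 2 it contributes at most $\delta|U_R|$ jobs to any chain of flexible jobs. Summing over $\mathcal F$ gives both bounds.
\end{proof}

The last lemma uses nothing about the intervals beyond Lemma~\ref{lem:intervals} and their lengths. Its first step is Graham's chain argument \cite{G66}.

\begin{lemma}\label{lem:edf}
Every flexible job $j$ is scheduled no later than $d_j$.
\end{lemma}
\begin{proof}
Suppose that some flexible job misses its deadline $D$. Call a flexible job $j$ \emph{urgent} if $d_j\le D$. By (a), the flexible predecessors of an urgent job are urgent. Call a slot, original or extra, \emph{slack} if it holds fewer than $m$ jobs that are fixed or urgent. Urgent jobs have priority, so every urgent job that is available in a slack slot is scheduled there. For an integer $a\in[1,D]$, let $\ell(a)=D-a+1$, and let $N(a)$ be the number of slack slots in the real interval $[a,D]$. We first prove the following.
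\begin{enumerate}[label=$(*)$]
\item If an urgent job $j$ is not scheduled before time $x\le D+\frac12$, then there is an integer $a\le r_j$ such that $[a,x)$ contains at most $2\delta\,\ell(a)$ slack slots.
\end{enumerate}
If $[r_j,x)$ contains no slack slot, stop. Otherwise let $t$ be the last one. The job $j$ is not scheduled in $t$, so it is not available there, and it has a flexible predecessor that is not scheduled before $t$. Let $i$ be a minimal such predecessor. It is urgent and $r_i\le r_j\le t$, so it is available in $t$ and is scheduled there. Repeat with $i$ and $t$ in place of $j$ and $x$.

Let $a$ be the value $r_i$ of the job $i$ at which the process stops. We have built a chain of flexible jobs with intervals inside $[a,D]$. It has a job in each slack slot of $[a,x)$, for the original $x$. Since $\ell(a)\ge\lambda$, part (c) gives $(*)$.

Apply $(*)$ to the late job with $x=D+\frac12$. As $2\delta\le1/(4q)$, some integer $a$ satisfies
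\begin{equation}\label{eq:a}
\ell(a)\ge\lambda\qquad\text{and}\qquad N(a)\le\frac{\ell(a)}{4q}.
\end{equation}
Take the smallest such $a\ge1$, and write $\ell=\ell(a)$. The interval $[a,D]$ has at least $\ell/q-1\ge\ell/q-\ell/\lambda$ extra slots. So the number of fixed or urgent jobs scheduled in $[a,D]$ is at least
\begin{equation}\label{eq:lower}
m\ell\Big(1+\frac1q-\frac1\lambda-\frac1{4q}\Big)=m\ell\Big(1+\frac{11}{16q}\Big).
\end{equation}

Next we show that all these jobs have their intervals inside $[a',D]$, for some $a'\le a$ with $\ell(a')\le\ell/(1-\frac1{8q})$. If all of them have $r_j\ge a$, take $a'=a$. Otherwise let $j$ be one with the smallest $r_j$. It is urgent. Applying $(*)$ with $x=a$ gives an $a'\le r_j<a$ with $N(a')\le N(a)+2\delta\,\ell(a')$. By the minimality of $a$, the integer $a'$ violates the second inequality in \eqref{eq:a}. Hence
\[
\frac{\ell(a')}{4q}<N(a')\le\frac{\ell}{4q}+2\delta\,\ell(a').
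\]
Multiplying by $4q$ and using $8q\delta=\frac1{8q}$ gives the bound on $\ell(a')$.

By (c), the number of these jobs is at most
\[
\Big(1+\frac2\lambda\Big)m\,\ell(a')\le m\ell\cdot\frac{8q+1}{8q-1}\le m\ell\Big(1+\frac2{7q}\Big),
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
At most $2T/q$ jobs are discarded. By Lemma~\ref{lem:edf}, every other job is scheduled within its interval, and by (b) no slot holds more than $m$ jobs. Precedences between flexible jobs hold by the definition of availability. Those involving a fixed job hold by (a). There are at most $T+T/q$ slots.
\end{proof}

\section{Conclusion and Open Problems}
For fixed $m$ and $\epsilon$, a constant number of Sherali-Adams rounds gives integrality gap $1+\epsilon$. Our constant is exponential in $m^2/\epsilon^3$, because each call averages over $L$ spacings and so must see $2^L$ cells at once. We do not know whether $\mathrm{poly}(m/\epsilon)$ rounds suffice.

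In view of \cite{OAI26,Jan26}, it is natural to ask whether some number of rounds depending only on $m$ makes the relaxation exact. It would also be interesting to prove Theorem~\ref{thm:hard} without the Small Set Expansion Hypothesis.

\section{Appendix}
We prove Theorem~\ref{thm:hard}. Using filler jobs to leave gaps of prescribed lengths comes from the classical NP-hardness proofs for this problem \cite{Ull75,LRK78}. We show that such a construction preserves a gap when it starts from the following result.

\begin{theorem}[{\cite[Section 4]{Man17}}]\label{thm:biclique}
Assume the Small Set Expansion Hypothesis, and let $\gamma>0$. Given a bipartite graph with $N$ vertices on each side, it is NP-hard to distinguish the case that it has a complete bipartite subgraph with at least $(\frac12-\gamma)N$ vertices on each side from the case that it has none with at least $\gamma N$ vertices on each side.
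\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $\gamma=0.01$ and assume $N\ge100$. Let $k=\lceil0.49N\rceil$ and $T=3N+k\le3.5N$. Create a \emph{long} job of length $2$ for each left vertex and a \emph{short} job of length $1$ for each right vertex. A long job precedes a short job exactly when their vertices are not adjacent.

Add a sequence of $T$ groups of unit \emph{filler} jobs, each group preceding the next. The sequence has three parts:
\begin{enumerate}[itemsep=0pt]
\item $2(N-k)$ groups of one job;
\item $2k$ groups that alternate between one job (a \emph{single}) and two jobs (a \emph{pair}), starting with a single;
\item $N+k$ groups of one job.
\end{enumerate}
The total length of all jobs is $3N+T+k=2T$.

Suppose that $A$ and $B$ are the left and right sides of a complete bipartite subgraph with $|A|=|B|=k$. Run one filler group per slot. Run the long jobs outside $A$ beside the first part, and the jobs of $B$ beside the singles of the second part. Beside the third part, run $A$ and then the remaining short jobs. This is a feasible schedule of makespan $T$.

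Conversely, take a schedule of makespan $T+\Delta$. Starting jobs as early as possible in the same order on each machine, we may assume that all start times are integers. At most $2\Delta$ machine positions are idle. Let the first part end at time $t_1=2(N-k)+\Delta_1$ and the second at time $t_2=t_1+2k+\Delta_2$. Then $\Delta_1,\Delta_2\ge0$ and $\Delta_1+\Delta_2\le\Delta$.

Among the slots $t_1+1,\dots,t_2$, suppose that $e$ hold no filler job, and that $u$ pairs are split over two slots. Then $e+u=\Delta_2$. A long job that runs entirely in these slots covers two consecutive slots. Neither holds a whole pair, and they cannot both hold singles. So the job uses a slot with no filler job or with half a pair. Such slots have $2e+2u$ positions left, so there are at most $2\Delta_2$ such long jobs. At most one long job runs across time $t_1$, since slot $t_1$ holds a filler job. By volume, at most $N-k+\Delta_1$ long jobs finish by $t_1$. Hence at least $k-2\Delta-1$ long jobs are unfinished at time $t_2$.

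Now consider the $k$ positions beside the singles of the second part. At most $2\Delta$ of them are idle. A long job covers at most one of them, and if it does, it finishes after $t_1$ and by $t_2$. There are at most $2\Delta_2+1$ such long jobs. Hence at least $k-4\Delta-1$ short jobs finish by $t_2$.

A long job that is unfinished at $t_2$ cannot precede a short job that is finished by $t_2$. So the graph has a complete bipartite subgraph with at least $k-4\Delta-1$ vertices on each side. If $\Delta\le0.03\,T\le0.105N$, this number is at least $0.07N-1\ge\gamma N$. A $1.03$-approximation therefore distinguishes the two cases of Theorem~\ref{thm:biclique}.
\end{proof}

\end{document}
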